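\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate,fullpage}
\newtheorem{thm}{Theorem}
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\def\eps{\varepsilon}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\one{\mathbf{1}}

\title{Minimum number of long monotone subsequences in permutations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for every sufficiently large $k$ and \emph{every} $n$, a permutation of $[n]$ has at least
$\sum_{i=0}^{k-1}\binom{\lfloor (n+i)/k\rfloor}{k+1}$ monotone subsequences of length $k+1$.
This is best possible, and it settles a conjecture of Myers for all but finitely many $k$.
For $n\ge k(2k-1)$ we also determine the extremal permutations.
The proof assigns disjoint regions of a lattice to the points of the permutation, measures these regions using random subsets, and finishes with a stability argument. It uses no computer assistance.
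\end{abstract}

\section{Introduction}

By the theorem of Erd\H{o}s and Szekeres~\cite{ES}, a permutation of $[n]=\{1,\dots,n\}$ with $n>k^2$ cannot avoid monotone subsequences of length $k+1$. Albert, Atkinson and Holton asked how few of them it can have (see~\cite{Myers}). Let $m_k(\tau)$ be the number of such subsequences in $\tau$.

Split $[n]$ into $k$ intervals of nearly equal lengths, and list the intervals from the highest to the lowest, each in increasing order. The number of monotone subsequences of length $k+1$ in the resulting permutation is
\[
M_k(n)=\sum_{i=0}^{k-1}\binom{\lfloor (n+i)/k\rfloor}{k+1}.
\]

\begin{conjecture}[Myers~\cite{Myers}]\label{con}
For all $k$ and $n$, every permutation $\tau$ of $[n]$ has $m_k(\tau)\ge M_k(n)$.
\end{conjecture}

Myers proved the case $k=2$, which follows from Goodman's formula~\cite{Goodman}. Balogh, Hu, Lidick\'y, Pikhurko, Udvari and Volec~\cite{BHLPUV} used flag algebras to prove the case $k=3$ for large $n$, and they found the extremal permutations. They also announced the cases $k=4,5$ of the asymptotic form of the conjecture, which says that the minimum density tends to $k^{-k}$ as $n\to\infty$. Bastos and Coregliano~\cite{BC} proved the asymptotic form for layered permutations. For unrestricted permutations it was, as far as we know, open for every $k\ge6$; see~\cite{Yuster} for a recent account. For large $k$, the conjecture was known just above the Erd\H{o}s--Szekeres threshold.

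\begin{thm}[Samotij and Sudakov~\cite{SS}]\label{thm:SS}
There is $c>0$ such that Conjecture~\ref{con} holds whenever $k$ is sufficiently large and $n\le k^2+ck^{3/2}/\log k$. If moreover $n\ne k^2+k+1$ and $m_k(\tau)=M_k(n)$, then all monotone subsequences of length $k+1$ in $\tau$ have the same direction.
\end{thm}

For $k>2$ and $n\ge k(2k-1)$, Myers~\cite{Myers} described explicitly the set $\mathcal W_n^k$ of permutations that have exactly $M_k(n)$ monotone subsequences of length $k+1$, all in the same direction. He conjectured that there are no other extremal permutations in this range, unless $(k,n)=(3,16)$. Our main result proves both conjectures for large $k$.

\begin{thm}\label{thm:main}
There is $k_0$ such that for all $k\ge k_0$ and all $n$, every permutation $\tau$ of $[n]$ satisfies
\[
m_k(\tau)\ge M_k(n).
\]
If equality holds and $n\ne k^2+k+1$, then all monotone subsequences of length $k+1$ in $\tau$ have the same direction. In particular, for $n\ge k(2k-1)$ equality holds if and only if $\tau\in\mathcal W_n^k$.
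\end{thm}

Hence the limiting minimum density is $k^{-k}$ for every $k\ge k_0$. The exception $n=k^2+k+1$ is necessary, by examples in~\cite{SS}. We use Theorem~\ref{thm:SS} only for $n\le k^2+k^{7/5}+k$.

Our starting point is Seidenberg's proof~\cite{Seid} of the Erd\H{o}s--Szekeres theorem. He labels each point by the lengths of the longest increasing and decreasing subsequences starting there, and notes that the labels are distinct. We record \emph{numbers} of subsequences instead of lengths, and distinct labels become disjoint regions. As in Goodman's formula, we look at all four quadrants around a point. We go from an approximate bound to the exact one through a stability theorem, as was done in~\cite{BHLPUV}.

Section~\ref{sec:paths} constructs the regions. Section~\ref{sec:weights} measures them and gives an approximate form of Theorem~\ref{thm:main}. The stability theorem is in Section~\ref{sec:stab}, and Theorem~\ref{thm:main} is deduced in Section~\ref{sec:exact}. Two lemmas about the hypergeometric distribution are proved in the appendix.

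\section{Subsequence Counts}\label{sec:paths}

We identify $\tau$ with the set of points $(t,\tau(t))$. Each point $x$ has four open quadrants, NE, NW, SW and SE. Let $v_i^+(x)$ and $v_i^-(x)$ count the increasing $i$-sets in its NE and SW quadrants. Let $u_j^+(x)$ and $u_j^-(x)$ count the decreasing $j$-sets in its NW and SE quadrants. For index $0$ these counts equal $1$.

A \emph{corner} is a choice of one of NE, SW and one of NW, SE. The reflections in the two diagonals preserve the direction of monotone sets and permute the four corners transitively. We therefore describe everything for the corner (NE, NW) and omit the signs. Classifying a set by its lowest point gives
\begin{equation}\label{eq:rec}
v_i(x)=\sum_{y\in \mathrm{NE}(x)}v_{i-1}(y),\qquad u_j(x)=\sum_{y\in \mathrm{NW}(x)}u_{j-1}(y).
\end{equation}

Fix $i,j\ge1$. When $x$ is understood, put $v'=v_{i-1}(x)$ and $u'=u_{j-1}(x)$. We define a lattice path $\gamma_x$ starting at $(v_i(x),u_j(x))$. Read the points $y$ lower than $x$ from top to bottom. If $y$ is to the right of $x$, take $v_{i-1}(y)$ unit steps right; otherwise take $u_{j-1}(y)$ unit steps up. After the last point, go up forever. A right step from $(v,u)$ \emph{covers} the lattice points in $\{v\}\times[u,u+u')$, and an up step from $(v,u)$ covers those in $[v,v+v')\times\{u\}$. Let $S_x$ be the set covered by $\gamma_x$.

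\begin{lem}\label{lem:tile}
No lattice point is covered twice, whether by one path or by two. If $y$ is to the left of $x$, then there are no vertices $(v,u)\in\gamma_x$ and $(\tilde v,\tilde u)\in\gamma_y$ with $v>\tilde v$ and $u<\tilde u$.
\end{lem}

\begin{proof}
For $0\le t\le n$, form a path $\Gamma_t$ from the origin by reading all points from top to bottom. A point $y$ in position greater than $t$ gives $v_{i-1}(y)$ right steps, and any other point gives $u_{j-1}(y)$ up steps. The path then goes up forever.

Let $x$ be in position $t$. By~\eqref{eq:rec}, the paths $\Gamma_{t-1}$ and $\Gamma_t$ agree up to $(v_i(x),u_j(x))$. From there $\Gamma_{t-1}$ takes $v'$ right steps and follows $\gamma_x+(v',0)$, while $\Gamma_t$ takes $u'$ up steps and follows $\gamma_x+(0,u')$. So $\Gamma_t$ lies weakly above and to the left of $\Gamma_{t-1}$, and $\gamma_x$ lies between them. Moreover, the steps of $\gamma_x$ cover the lower left corner of each unit square between them exactly once. Both statements follow.
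\end{proof}

We will measure $S_x$ using random sets. Let $m\ge k$, and put
\[
D=\binom mk,\qquad p=\frac{k+1}{m+1},\qquad q=1-p.
\]
Let $T=\{t_1<\dots<t_k\}$ be a uniform $k$-subset of $[m]$, and let $T^*$ be a uniform $(k+1)$-subset of $[m+1]$. Put $N_r=|T\cap[r]|$. Let $R_i$ be the rank of $\{t_1,\dots,t_i\}$ in the colexicographic order of $i$-sets, with ranks starting from $0$. Thus $R_0=0$, and $R_i<\binom ri$ if and only if $t_i\le r$. Define $N_r^*$ and $R_i^*$ from $T^*$ in the same way. If $1\le i\le k$, $s<m$ and $\binom si\le v<\binom{s+1}i$, then
\begin{equation}\label{eq:atoms}
\P(R_i^*=v)=\frac pD\binom{m-s}{k+1-i},\qquad p\,\P(R_i=v)=\frac{k+1-i}{m-s}\,\P(R_i^*=v).
\end{equation}
Hence the functions
\[
\psi_i(v)=\P(R_i<v),\qquad \phi_i(v)=\P(R_i^*<v),
\]
interpolated between integers, are concave and are linear between consecutive breakpoints $\binom ri$. Let $\theta_i$ be the function that is linear between these breakpoints, has $\theta_i\big(\binom ri\big)=\P(N_r^*=i)$ for $r\le m+1$, and vanishes afterwards.

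Deleting a random element of $T^*$, together with its position in the ground set, produces a copy of $T$ with $N_r^*-1\le N_r\le N_r^*$. Therefore
\begin{equation}\label{eq:psiphi}
\psi_i\le\phi_i\le\psi_i+\theta_i.
\end{equation}

\begin{lem}\label{lem:thick}
For $1\le i\le k\le m$ and integers $v,v'\ge0$,
\[
\phi_i(v+v')-\phi_i(v)\ \ge\ p\,\P(R_{i-1}<v',\ R_i\ge v)\ \ge\ p\big(\psi_{i-1}(v')-\psi_i(v)\big).
\]
\end{lem}

\begin{proof}
For an $(i-1)$-set $S$ of rank less than $v'$, let $s$ be the least integer above all of $S$ such that $S\cup\{s\}$ has rank at least $v$. The number of sets $T$ that begin with $S$ and have $R_i\ge v$ equals the number of sets $T^*$ that begin with $S\cup\{s\}$. Indeed, in both cases we choose $k+1-i$ elements from $m+1-s$ positions. There are $v'$ distinct sets $S\cup\{s\}$, all of rank at least $v$. Since $\P(R_i^*=w)$ is non-increasing in $w$, the first inequality follows. The second is immediate.
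\end{proof}

Together with~\eqref{eq:psiphi}, this gives
\begin{equation}\label{eq:online}
\phi_i(v+v')\ge q\,\phi_i(v)+p\,\psi_{i-1}(v').
\end{equation}
This inequality was suggested by the online selection problem of Samuels and Steele~\cite{SaSt}.

We also use these facts conditionally. Suppose that both $T$ and $T^*$ begin with the $i$-set of rank $v$, whose largest element is $s$. Their remaining parts are again uniform sets of the above kind, with $k,m,p$ replaced by $k-i$, $m-s$ and $\hat p$, where by~\eqref{eq:atoms}
\begin{equation}\label{eq:cond}
\hat p=\frac{k+1-i}{m+1-s},\qquad \hat p\,\P(R_i^*=v)=p\,\P(R_i=v).
\end{equation}

Finally, the increasing sets in a quadrant form a simplicial complex. The Kruskal--Katona theorem~\cite{Kat,Kru} says that the first $v_i(x)$ sets of size $i$ in colexicographic order, taken over all $i$, also form one. So the events $\{R_i<v_i(x)\}$ decrease with $i$. Also, for $i\ge1$, if $v_i(x)\le\binom ri$ then $v_{i+1}(x)\le\binom r{i+1}$.

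\section{Weight Settings}\label{sec:weights}

From now on we assume that
\begin{equation}\label{eq:range}
km<n\le k(m+1)\qquad\text{and}\qquad m\ge k+k^{2/5}.
\end{equation}
Then $q\ge k^{-3/5}/2$, while $p$ may be arbitrarily small. Also,
\begin{equation}\label{eq:M}
M_k(n)=k\binom m{k+1}+(n-km)D=D\Big(n-\frac{k^2}p\Big),\qquad M_k(n)-M_k(n-1)=D.
\end{equation}

We argue along an arbitrary sequence of instances with $k\to\infty$, and the points and indices under discussion may depend on $k$. A quantity is \emph{negligible} if its absolute value is at most $k^{-\omega(1)}$, and \emph{substantial} if it is at least $k^{-O(1)}$. A non-negative quantity that is not negligible is substantial along a subsequence, and we pass to subsequences freely. Since all choices are arbitrary, the bounds we obtain are uniform. The letter $\eps$ stands for a negligible quantity that may change from line to line.

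Unless stated otherwise, the indices $i,j$ are at most $2k/3$. Put
\[
h=\lceil k^{1/5}/q\rceil=O(k^{4/5}),\qquad \sigma_i=\sqrt{q\max(i,h)}\,\log k,\qquad \eta=k^{-1/11},\qquad L=\lceil 3/p\rceil.
\]
Call $s$ \emph{typical for $i$} if $|ps-i|\le\sigma_i$. Bernstein's inequality holds for sampling without replacement~\cite{Hoef}, so the $i$th element of $T$ or $T^*$ is typical except with negligible probability. A rank is typical if the largest element of the corresponding set is. A direct calculation gives
\begin{equation}\label{eq:haz}
\frac{k-i+O(1)}{m-s+O(1)}=p+o(\eta pq)\qquad\text{if } i\le0.7k \text{ and } |ps-i|=O\big(\sqrt{kq}\log k\big).
\end{equation}
The next two lemmas are proved in the appendix.

\begin{lem}\label{lem:est}
Let $1\le i\le 2k/3$.
\begin{enumerate}[(a)]
\item If $i\ge h$, then $\min(\psi_i,1-\psi_i)\le O(\sigma_i)\theta_i+\eps$.
\item If $E$ is determined by the first $h$ elements of $T$ and $F$ by the last $\lfloor 2k/3\rfloor$, then $\P(E\cap F)=(1+o(1))\P(E)\P(F)\pm\eps$.
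\item If $1-\psi_i(v)$ is negligible, then so is $1-\psi_i(\lfloor v/2\rfloor)$.
\item Let $\psi_i(v)$ and $1-\psi_i(v)$ be substantial, and let $r$ be least with $v\le\binom ri$. Then the events $\{r<t_i,\ t_{i+1}\le r+L\}$ and $\{R_i<v,\ t_{i+1}>r+L\}$ both have substantial probability.
\end{enumerate}
\end{lem}

\begin{lem}\label{lem:three}
Let $p_-=pq/40$, $p_0=p+\eta pq$ and $p_+=p+pq/2$. For $h<i\le 2k/3$ and $v,v'\ge0$,
\[
\phi_i(v+v')-(1-t)\phi_i(v)-t\phi_{i-1}(v')\ \ge\ -p\eps+
\begin{cases}
t\,\theta_{i-1}(v')/3&\text{if }t=p_-,\\
-O(t-p)\,\theta_{i-1}(v')&\text{if }t\in\{p_0,p_+\}.
\end{cases}
\]
\end{lem}

Let $(\lambda_i)$ be the probability distribution on the integers in $[k/3,2k/3]$ with $\lambda_i$ proportional to $\exp(-|i-k/2|\log^2k/k)$. Put $c_i=\sum_{l\ge i}\lambda_l$. Then
\begin{equation}\label{eq:lambda}
\sum_{i\ge1}c_i=\frac k2,\qquad \lambda_i\le O\Big(\frac{\log^2k}k\Big)c_{i+1}+\eps.
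\end{equation}
For the second statement, either $\lambda_i$ is negligible or the next $\lfloor k/\log^2k\rfloor$ weights are all at least $\lambda_i/e$.

A \emph{cell} is a corner together with a pair $1\le i,j\le 2k/3$. It is \emph{outer} if $\min(i,j)\le h$, and \emph{inner} otherwise. In an outer cell, let $\bar T$ and $\bar T^*$ be the mirror images of $T$ in $[m]$ and of $T^*$ in $[m+1]$. In an inner cell, let them be independent copies of $T$ and $T^*$. Write $\bar R_j$ and $\bar R_j^*$ for their ranks, and let $\mu$ be the law of $(R_i^*,\bar R_j^*)$. Define
\[
a_{ij}(x)=\frac{\mu(S_x)}p,\qquad a(x)=\sum_{\text{cells}}c_ic_j\,a_{ij}(x),\qquad
f(x)=\frac1D\sum_l\lambda_l\big(v_l^+v_{k-l}^-+u_l^+u_{k-l}^-\big)(x).
\]
Sums over cells always include all four corners. Lemma~\ref{lem:tile} and~\eqref{eq:lambda} give the first two of the following relations. The third holds because, for each $l$, every monotone $(k+1)$-set is counted at exactly one of its points.
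\begin{equation}\label{eq:sums}
\sum_xa_{ij}(x)\le\frac1p,\qquad \sum_xa(x)\le\frac{k^2}p,\qquad \sum_xf(x)=\frac{m_k(\tau)}D.
\end{equation}
In view of~\eqref{eq:M}, we would like to have $a(x)+f(x)\ge1$ for every $x$.

Fix $x$ and a corner. Put $\Psi_i=\psi_i(v_i(x))$ and $\bar\Psi_j=\psi_j(u_j(x))$. Let $I$ be the largest $i\le2k/3$ with $R_i<v_i(x)$, and let $J$ be the largest $j\le 2k/3$ with $\bar R_j<u_j(x)$. By the Kruskal--Katona theorem, $\P(I\ge i)=\Psi_i$ and $\P(J\ge j)=\bar\Psi_j$. In the cell $(i,j)$ put
\[
E(v)=\{R_{i-1}<v',\ R_i\ge v\},\qquad F(u)=\{\bar R_{j-1}<u',\ \bar R_j\ge u\},
\]
\[
w_{ij}(x)=\P\big(E(v_i(x))\cap F(u_j(x))\big)=\P(I=i-1,\ J=j-1).
\]
Summing over the two quadrants NE and SW, define
\[
\rho=\sum_\pm\E\,c_{I+1},\qquad \rho_1=\sum_\pm\E[c_{I+1}\one_{I\ge h}],\qquad \Theta=\sum_\pm\sum_{i\ge h}c_{i+1}\theta_i(v_i(x)).
\]
Define $\bar\rho,\bar\rho_1,\bar\Theta$ in the same way from NW and SE.

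The set $T$ is determined by its first $l$ and last $k-l$ elements, so
\begin{equation}\label{eq:glue}
\psi_l(v)+\psi_{k-l}(\tilde v)\le1+v\tilde v/D.
\end{equation}
As $\E\,c_{I+1}=1-\sum_l\lambda_l\Psi_l$ and $\lambda_l=\lambda_{k-l}$, we get $\rho\ge1-\sum_l\lambda_lv_l^+v_{k-l}^-/D$, and similarly for $\bar\rho$. Hence
\begin{equation}\label{eq:rho}
\min(\rho,\ \bar\rho,\ \rho\bar\rho)\ge1-f(x).
\end{equation}

\begin{prop}\label{prop:key}
For every point $x$ we have $a_{ij}\ge w_{ij}$ in all outer cells, and
\[
a(x)\ \ge\ \rho\bar\rho+\Omega(q)\,\Theta\bar\Theta+\sum_{\textup{outer}}c_ic_j(a_{ij}-w_{ij})-\eps.
\]
\end{prop}

By~\eqref{eq:M}, \eqref{eq:sums} and~\eqref{eq:rho}, this already shows that $m_k(\tau)\ge M_k(n)-\eps nD$.

\begin{proof}
\emph{Outer cells.} Condition on the first $i$ elements, and apply Lemma~\ref{lem:thick} to the mirror images of the remaining parts. This is allowed because $i+j\le k$. With~\eqref{eq:cond} we obtain
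\begin{equation}\label{eq:step}
\mu\big(\{v\}\times[u,u+u')\big)\ge p\,\P\big(R_i=v,\ F(u)\big).
\end{equation}
The symmetric bound holds for up steps. So each step of $\gamma_x$ covers measure at least $p$ times the decrease of $\P(E(v)\cap F(u))$ along that step. This probability starts at $w_{ij}$ and ends at $0$. Thus $a_{ij}\ge w_{ij}$.

Since $c_i=1$ for $i\le h$, the sum of $c_ic_jw_{ij}$ over the outer cells of one corner is
\[
\E[\one_{I<h}\,c_{J+1}]+\E[c_{I+1}\one_{J<h}]-\P(I<h,\ J<h).
\]
We compare this with its value for independent $I$ and $J$. The $k$-subsets of $[m]$ form a distributive lattice under the componentwise order, in which $\{I<h\}$ is an up-set and $\{J<h\}$ is a down-set. By the FKG inequality~\cite{FKG}, $\P(I<h,J<h)\le\P(I<h)\P(J<h)$.

Next, $c_{J+1}=1-\sum_j\lambda_j\one_{J\ge j}$. Apply Lemma~\ref{lem:est}(b) to the less likely of $\{I\ge h\}$ and its complement, and to the less likely of $\{J\ge j\}$ and its complement. Then use Lemma~\ref{lem:est}(a) and~\eqref{eq:lambda}. This gives
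\[
|\mathrm{Cov}(\one_{I<h},c_{J+1})|\le O(\sigma_h)\theta_h(v_h)\sum_j\lambda_j\sigma_j\theta_j(u_j)+\eps
\le O\big(q\sqrt{h/k}\,\log^4k\big)\Theta\bar\Theta+\eps.
\]
The middle term is treated in the same way. Summing over the corners,
\begin{equation}\label{eq:outer}
\sum_{\text{outer}}c_ic_jw_{ij}\ge\rho\bar\rho-\rho_1\bar\rho_1-o(q)\Theta\bar\Theta-\eps.
\end{equation}

\emph{Inner cells.} For integers $v\ge v_i=v_i(x)$, put $\Pi(v)=\phi_i(v+v')-\phi_i(v)$ and $b(v)=\phi_i(v)-\phi_i(v_i)$. Let
\[
\Lambda_i(t)=\min_{v\ge v_i}\big(\Pi(v)+t\,b(v)\big),\qquad 0\le t\le1.
\]
This function is concave, has slopes in $[0,1]$, and vanishes at $0$. Hence
\[
\int_0^1\big(\Lambda_i'(t)-b(v)\big)_+dt=\max_t\big(\Lambda_i(t)-t\,b(v)\big)\le\Pi(v).
\]
Define $\bar\Pi,\bar b,\bar\Lambda_j$ similarly, and follow the quantity
$\int_0^1(\Lambda_i'-b(v))_+(\bar\Lambda_j'-\bar b(u))_+\,dt$
along $\gamma_x$. A right step decreases it by at most $\P(R_i^*=v)\bar\Pi(u)$, which is the measure covered by that step. The same holds for up steps. The quantity is eventually $0$, because $\bar\Pi(u)$ is. So $p\,a_{ij}\ge\int_0^1\Lambda_i'\bar\Lambda_j'$. With $\Lambda=\sum_\pm\sum_{i>h}c_i\Lambda_i$ and $\bar\Lambda$ defined likewise, we get
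\begin{equation}\label{eq:integral}
p\sum_{\text{inner}}c_ic_ja_{ij}\ge\int_0^1\Lambda'\bar\Lambda'.
\end{equation}

We claim that, up to additive errors $p\eps$,
\begin{equation}\label{eq:four}
\begin{aligned}
\Lambda(p_0)&\ge p\rho_1, &\qquad \Lambda(p_-)&\ge p_-(\rho_1+\Theta/4),\\
\Lambda(p_0)&\ge p_0\big(\rho_1-o(q)\Theta\big), & \Lambda(p_+)&\ge p_+\big(\rho_1-O(q)\Theta\big).
\end{aligned}
\end{equation}
By~\eqref{eq:atoms} and~\eqref{eq:haz}, $p(\psi_i(v)-\Psi_i)\le p_0b(v)+p\eps$. Lemma~\ref{lem:thick} therefore gives $\Lambda_i(p_0)\ge p(\Psi_{i-1}-\Psi_i-\eps)$, and the first bound follows by summing. The other three follow by summing Lemma~\ref{lem:three}, since by~\eqref{eq:psiphi} and~\eqref{eq:lambda}
\[
\sum_\pm\sum_{i>h}c_i\big(\phi_{i-1}(v_{i-1})-\phi_i(v_i)\big)
=\sum_\pm\Big(\phi_h(v_h)-\sum_i\lambda_i\phi_i(v_i)\Big)\ge\rho_1-o(q)\Theta-\eps.
\]
The same bounds hold with bars. The quantities $\Lambda(t)/t$, $\rho_1$ and $\Theta$ are $O(k)$, so the errors remain of the form $p\eps$ below, and we omit them. By~\eqref{eq:outer} and~\eqref{eq:integral}, it remains to show that
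\begin{equation}\label{eq:goal}
\int_0^1\Lambda'\bar\Lambda'\ge p\rho_1\bar\rho_1+\Omega(pq)\Theta\bar\Theta.
\end{equation}
Both derivatives are non-negative and non-increasing. By Chebyshev's inequality, the mean of their product over any interval is at least the product of their means. Let $\delta>0$ be a small absolute constant.

Suppose first that $\Theta\le\delta\rho_1$ and $\bar\Theta\le\delta\bar\rho_1$. Using the interval $[0,p_+]$, the integral is at least $p_+(1-q/20)^2\rho_1\bar\rho_1\ge p(1+q/4)\rho_1\bar\rho_1$. This implies~\eqref{eq:goal}.

Otherwise, by symmetry, $\bar\Theta>\delta\bar\rho_1$. Put $X=\Lambda(p_0)/p_0$ and $X_-=\Lambda(p_-)/p_-\ge X$, and define $Y,Y_-$ from $\bar\Lambda$. Using the intervals $[0,p_-]$ and $[p_-,p_0]$, we find
\[
\int_0^1\Lambda'\bar\Lambda'\ge p_0XY+p_-(X_--X)(Y_--Y).
\]
By~\eqref{eq:four}, $p_0XY\ge pX\bar\rho_1\ge p\rho_1\bar\rho_1-o(pq)\Theta\bar\Theta$. Since $\Lambda(p_0)\ge\Lambda(p_-)$, we also have $X=\Omega(q\Theta)$, and likewise $Y=\Omega(q\bar\Theta)$. There are three cases.
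\begin{itemize}
\item If $X\ge\rho_1+\Theta/8$, then $p_0XY\ge p\rho_1\bar\rho_1+p\Theta Y/8$.
\item If $Y\ge\bar\rho_1+\bar\Theta/8$, then $p_0XY\ge pX\bar\rho_1+pX\bar\Theta/8$.
\item If neither holds, then $p_-(X_--X)(Y_--Y)\ge p_-\Theta\bar\Theta/64$.
\end{itemize}
Each case gives~\eqref{eq:goal}.
\end{proof}

\section{Stability Property}\label{sec:stab}

\begin{thm}\label{thm:stab}
Let $k$ be sufficiently large and assume~\eqref{eq:range}. Suppose that $m_k(\tau)\le M_k(n)$ and that each point lies in at most $D$ monotone $(k+1)$-sets. After possibly reversing $\tau$, its points can be partitioned into $V_0,V_1,\dots,V_k$ so that:
\begin{enumerate}[(i)]
\item $|V_0|\le k^{-100}m$;
\item each of $V_1,\dots,V_k$ contains at most $k^{-100}m^2$ increasing pairs;
\item if $1\le i<j$, then no point of $V_j$ is NE of a point of $V_i$.
\end{enumerate}
\end{thm}

We prepare with three facts, each of which also holds for decreasing sets. Call a set $X$ of points \emph{large} if $p|X|$ is substantial.

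\begin{description}
\item[Property A:] If $\mathrm{NE}(x)$ contains a large set of points $y$ with $\Psi_{i-1}(y)\ge\delta$, where $\delta$ is substantial, then $\Psi_i(x)$ is substantial.
\item[Property B:] If $\Psi_i$ and $1-\Psi_i$ are substantial, then so is $\P(I=i)$.
\item[Property C:] Two values that $I$ takes with substantial probability differ by $O(k^{3/5})$.
\end{description}

For Property A, let $t$ be the size of the set. Iterating~\eqref{eq:online} gives $\phi_i(v_i(x))\ge\delta(1-q^t)$, and~\eqref{eq:atoms} gives $\psi_i\ge\phi_i/3$. For Property B, the second event in Lemma~\ref{lem:est}(d) implies $I=i$, by Kruskal--Katona. For Property C, suppose that $\P(I<i)$ is substantial. Then $v_i(x)\le\binom si$ for $s=\lceil(i+\sigma_i)/p\rceil$. By Kruskal--Katona, $\P(I\ge i+k^{3/5})\le\P(N_s\ge i+k^{3/5})$, which is negligible.

Call $\gamma_x$ \emph{flat} if it has a vertex $(v,u)$ with $\P(E(v))$ negligible and $\P(F(u))$ substantial. Call it \emph{upright} if it has a vertex with $\P(E(v))$ substantial and $\P(F(u))$ negligible. Both probabilities are non-increasing along the path, so no path is both flat and upright.

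\begin{lem}\label{lem:shape}
Let $(i,j)$ be a cell with $i\ge2$, and let $w_{ij}(x)$ be substantial.
\begin{enumerate}[(a)]
\item If $1-\Psi_{i-1}$ and $\Psi_i$ are negligible, then $a_{ij}\ge w_{ij}-\eps$. If also $a_{ij}\le w_{ij}+\eps$, then $\gamma_x$ is flat.
\item If $j\ge2$ and both $1-\Psi_{i-1}$ and $1-\bar\Psi_{j-1}$ are negligible, then $a_{ij}-w_{ij}$ is substantial.
\item If the cell is outer, $1-\Psi_{i-1}$ is substantial and $a_{ij}\le w_{ij}+\eps$, then $\gamma_x$ is upright.
\end{enumerate}
The same holds with the two directions, and the words flat and upright, exchanged.
\end{lem}

\begin{proof}
Suppose that $1-\Psi_{i-1}$ is negligible. We first show that for all $v$ and $u$,
\begin{equation}\label{eq:steep}
\mu\big([v,v+v')\times\{u\}\big)\ge p(1+q/2)\,\mu\big([v,\infty)\times\{u\}\big)-p\eps_u,
\end{equation}
where $\eps_u\ge0$ and $\sum_u\eps_u$ is negligible. By Lemma~\ref{lem:est}(c), $\xi=1-\psi_{i-1}(\lfloor v'/2\rfloor)$ is negligible. Applying~\eqref{eq:online} twice with increment $\lfloor v'/2\rfloor$ gives
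\[
\phi_i(v+v')-\phi_i(v)\ge p(1+q)\big(1-\phi_i(v)\big)-2p\xi.
\]
This proves~\eqref{eq:steep} in an inner cell. In an outer cell, apply the same argument after conditioning on the last $j$ elements. For typical $u$ we have $\hat p=p+o(pq)$ by~\eqref{eq:haz}. By~\eqref{eq:cond}, the resulting error terms sum to at most $2p\xi$. For atypical $u$, take $\eps_u=2\P(\bar R_j^*=u)$.

We also need to compare laws. At a pair of typical ranks, $\mu$ and the law of $(R_i,\bar R_j)$ agree up to a factor $1+o(q)$. In an inner cell this follows from~\eqref{eq:atoms} and~\eqref{eq:haz}, and it holds for $(R_i^*,\bar R_j)$ too. In an outer cell the ratio is $p(m+1-s-\bar s)/(k+1-i-j)$, where $s,\bar s$ are the largest elements of the two sets, so~\eqref{eq:haz} applies again.

(a) Let $R=R_i$ in an outer cell and $R=R_i^*$ in an inner cell. Follow $W=\P(R\ge v,\ F(u))$ along $\gamma_x$. As $\phi_i\le3\psi_i$, it starts at no less than $w_{ij}-\eps$. By~\eqref{eq:step} or Lemma~\ref{lem:thick}, a right step covers at least $p$ times the decrease of $W$. By~\eqref{eq:steep} and the comparison of laws, the up steps together cover at least $p(1+q/3)\Delta-p\eps$, where $\Delta$ is the total decrease of $W$ along them. So $a_{ij}\ge w_{ij}+q\Delta/3-\eps$.

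If $a_{ij}\le w_{ij}+\eps$, then $\Delta$ is negligible. Let $(v,u)$ be the last vertex with $\P(F(u))>\P(F(u_j))/2$. Then $\Delta\ge\P(R\ge v,\ F(u_j)\setminus F(u+1))$. By independence or Lemma~\ref{lem:est}(b), $\P(R\ge v)$ is negligible. Hence so is $\P(R_i\ge v)$, and $\gamma_x$ is flat.

(b) Follow $\mu([v,\infty)\times[u,\infty))$, which starts at no less than $(1-o(q))w_{ij}-\eps$. Now~\eqref{eq:steep} holds in both directions, so $a_{ij}\ge(1+q/3)w_{ij}-\eps$.

(c) Let $r$ be least with $v'\le\binom r{i-1}$, and put $v^*=\binom{r+L}i$. By Lemma~\ref{lem:est}(d), the events $E(v^*)$ and $G=\{r<t_{i-1},\ t_i\le r+L\}$ have substantial probability. If $\gamma_x$ never reaches the line $v=v^*$, it is upright. Otherwise let it reach this line at $(v^*,u^*)$.

On $G$ we have $v_i(x)\le\binom ri\le R_i<v^*$ and $R_{i-1}\ge v'$. So for every value $v$ that $R_i$ takes on $G$, the path has a right step from some $(v,u)$ with $u\le u^*$, and this step does not decrease $\P(E(v)\cap F(u))$. By~\eqref{eq:step}, these steps give $a_{ij}-w_{ij}\ge\P(G\cap F(u^*))$. Lemma~\ref{lem:est}(b) now shows that $\P(F(u^*))$ is negligible.
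\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stab}]
Each point lies in at most $D$ monotone $(k+1)$-sets, so $f(x)\le\max_l\lambda_l=o(1)$. By~\eqref{eq:M} and~\eqref{eq:sums}, $\sum_x(a(x)+f(x)-1)\le0$. Each term is at least $-\eps$, by Proposition~\ref{prop:key} and~\eqref{eq:rho}. Hence all but $\eps n$ points satisfy
\begin{equation}\label{eq:good}
a(x)\le1-f(x)+\eps\le\rho\bar\rho+\eps.
\end{equation}
Call these points \emph{good}. Since $pn\le k(k+1)$, the other points number at most $\eps/p$. Put
\[
Z=\max_{\pm,\,i\ge1}c_{i+1}\min(\Psi_i,1-\Psi_i),
\]
and define $\bar Z$ similarly.

\begin{claim}\label{cl:sharp}
For a good point, $\min(Z,\bar Z)$ is negligible. So are $c_ic_j(a_{ij}-w_{ij})$ and $c_ic_j\big(w_{ij}-\P(I=i-1)\P(J=j-1)\big)$ in every cell.
\end{claim}

\begin{proof}
By~\eqref{eq:good} and Proposition~\ref{prop:key}, $\Theta\bar\Theta$ is negligible, and so is $c_ic_j(a_{ij}-w_{ij})$ in every outer cell. Suppose that $Z$ and $\bar Z$ are both substantial. Then there is a cell with $i,j\ge2$ in which $c_i$, $c_j$, $\Psi_{i-1}$, $1-\Psi_{i-1}$, $\bar\Psi_{j-1}$ and $1-\bar\Psi_{j-1}$ are all substantial. If it is inner, then $\Theta\bar\Theta$ is substantial by Lemma~\ref{lem:est}(a). If it is outer, then $w_{ij}$ is substantial by Property B and Lemma~\ref{lem:est}(b), and Lemma~\ref{lem:shape}(c) makes $\gamma_x$ both upright and flat. Either way we have a contradiction.

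Say $Z$ is negligible. If $c_i$ is substantial, then so is $c_{i+1}$ by~\eqref{eq:lambda}, and each of $\Psi_{i-1},\Psi_i$ is within $\eps$ of $0$ or $1$. This gives the last assertion, and hence $\sum c_ic_jw_{ij}=\rho\bar\rho\pm\eps$. With Lemma~\ref{lem:shape}(a), it also gives $c_ic_j(a_{ij}-w_{ij})\ge-\eps$ in the inner cells. The sum of these differences over all cells is at most $\eps$ by~\eqref{eq:good}, so each is negligible.
\end{proof}

Fix a negligible $\eps_1$ with $\min(Z,\bar Z)\le\eps_1$ for all good points. Let $K$ be the largest index with $c_K\ge1/3$. From now on we consider only cells with $i,j\le K$. In each corner, let $A_i$ be the set of good points with $Z\le\eps_1$ and $\P(I=i-1)>1/2$. For such points $1-\Psi_{i-1}$ and $\Psi_i$ are negligible. Define $B_j$ in the same way from $\bar Z$ and $J$. Put
\[
\alpha_{ij}=p\sum_{x\in A_i}w_{ij}(x),\qquad\beta_{ij}=p\sum_{x\in B_j}w_{ij}(x).
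\]
The sum of $a(x)$ over the good points is at least $n-m_k(\tau)/D-\eps n\ge(k^2-\eps)/p$. By~\eqref{eq:sums}, in each of our cells the sum of $a_{ij}(x)$ over the good points is therefore at least $(1-\eps)/p$. Claim~\ref{cl:sharp} now gives
\begin{equation}\label{eq:full}
\alpha_{ij}+\beta_{ij}\ge1-\eps.
\end{equation}
If $\alpha_{ij}$ is substantial, then $w_{ij}$ is substantial on a large subset of $A_i$, because $pn=O(k^2)$. When $i\ge2$, the paths of these points are flat by Lemma~\ref{lem:shape}(a).

\begin{claim}\label{cl:cross}
Let $i\ge2$ and let $\alpha_{ij}$ be substantial. Then there is no large set $Y\subseteq B_j$ whose points have substantial $w_{ij}$ and upright paths.
\end{claim}

\begin{proof}
Suppose that $Y$ exists, and let $X\subseteq A_i$ be the large set just described. The two sets are disjoint. If $x\in X$ is to the left of $y\in Y$, then $y\in\mathrm{NE}(x)$ or $x\in\mathrm{NW}(y)$. Since $\Psi_i(x)$ and $\bar\Psi_j(y)$ are negligible, Property A bounds the number of such pairs by $(|X|+|Y|)\eps/p<|X||Y|$. So some $y\in Y$ is to the left of some $x\in X$.

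The flat path $\gamma_x$ has a vertex $(v,u)$ with $1-\psi_i(v)$ negligible and $1-\psi_j(u)$ substantial. The upright path $\gamma_y$ has a vertex $(\tilde v,\tilde u)$ with $1-\psi_i(\tilde v)$ substantial and $1-\psi_j(\tilde u)$ negligible. Thus $v>\tilde v$ and $u<\tilde u$, contrary to Lemma~\ref{lem:tile}.
\end{proof}

For $i,j\ge2$, Claim~\ref{cl:cross} and Lemma~\ref{lem:shape}(a) show that $\min(\alpha_{ij},\beta_{ij})$ is negligible. By~\eqref{eq:full}, exactly one of the two is at least $1-\eps$. We say accordingly that the cell has \emph{type $A$} or \emph{type $B$}. Let $\kappa=\lceil k/2\rceil$. Reversing $\tau$ if necessary, assume that the cell $(\kappa,\kappa)$ of the corner (NE, NW) has type $A$.

\begin{claim}\label{cl:type}
In all four corners, every cell with $2\le i,j\le K$ has type $A$.
\end{claim}

\begin{proof}
Let $(i,j)$ have type $A$. We first show that
\begin{equation}\label{eq:spread}
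\alpha_{i,j-1}\text{ is substantial, and so is }\alpha_{i,j+1}\text{ if }j<K.
\end{equation}
Let $X=\{x\in A_i:w_{ij}(x)\ge k^{-4}\}$. Then $p|X|\ge1-3k^{-2}>p$, so $|X|\ge2$.

For $x\in X$, Lemma~\ref{lem:shape}(b) shows that $\P(J\le j-2)$ is substantial. If $\P(J=j-2)$ were negligible, then $j\ge3$ and both $\bar\Psi_{j-2}$ and $1-\bar\Psi_{j-2}$ would be substantial. This contradicts Property B. So $\alpha_{i,j-1}$ is substantial.

By Property A, $X$ has at most $\eps|X|^2$ increasing pairs, and hence at least $|X|^2/8$ decreasing pairs. So at least $|X|/16$ points of $X$ have at least $|X|/16$ points of $X$ to their NW. For these points $\bar\Psi_j$ is substantial by Property A, and $1-\bar\Psi_j\ge k^{-4}$. By Property B, $\P(J=j)$ is substantial for them. This proves~\eqref{eq:spread}.

It follows that, for large $k$, type $A$ passes from $(i,j)$ to $(i,j\pm1)$ within the range $[2,K]$. Symmetrically, type $B$ passes from $(i,j)$ to $(i\pm1,j)$. If $(i,j)$ had type $A$ and $(i',j')$ had type $B$ in the same corner, then $(i,j')$ would have both types. So each corner has only one type.

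To compare corners, take the set $X$ for the cell $(\kappa,\kappa)$ of (NE, NW), and let $x\in X$. By Property C, $\E\,c_{I+1}$ and $\E\,c_{J+1}$ equal $1/2+o(1)$ in the quadrants NE and NW. By~\eqref{eq:rho} and~\eqref{eq:good}, $\rho$ and $\bar\rho$ equal $1+o(1)$, so the same is true in SW and SE. In any corner, let $i-1$ and $j-1$ be the most likely values of $I$ and $J$. By Property C again, $c_i$ and $c_j$ equal $1/2+o(1)$. Thus $2\le i,j\le K$, $x\in A_i$, and $w_{ij}(x)$ is substantial. By the pigeonhole principle, every corner has a cell of type $A$.
\end{proof}

By Claim~\ref{cl:type} and~\eqref{eq:spread}, $\alpha_{ij}$ is substantial whenever $2\le i\le K$ and $1\le j\le K$.

Suppose that, for some $2\le i\le K$ and one of the quadrants NE, SW, the quantity $\min(\Psi_{i-1},1-\Psi_{i-1})$ is substantial on a large set $Y$ of good points. These points have $\bar Z\le\eps_1$. Since $\bar\rho\ge1-o(1)$, each of them has $\E\,c_{J+1}\ge0.49$ in one of the quadrants NW, SE, and so lies in some $B_j$ with $j\le K$. Passing to a large subset, we may assume that this quadrant and $j$ are the same throughout $Y$. By Property B, $w_{ij}$ is substantial on $Y$. The paths are upright, by Lemma~\ref{lem:shape}(a) if $j\ge2$ and by Lemma~\ref{lem:shape}(c) if $j=1$. This contradicts Claim~\ref{cl:cross}.

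Hence, outside a set $V_0$ of at most $\eps/p$ points, each $\Psi_i^\pm=\psi_i(v_i^\pm(x))$ with $i<K$ is within $\eps$ of $0$ or $1$. For $i\le\kappa$, let $V_i$ consist of the points outside $V_0$ with $\Psi^+_{i-1}$ near $1$ and $\Psi_i^+$ near $0$. Every remaining point has $\Psi^+_\kappa$ near $1$. If $\Psi^-_{k-\kappa}$ were also near $1$, then Lemma~\ref{lem:est}(c) and~\eqref{eq:glue} would give $v^+_\kappa v^-_{k-\kappa}\ge(4-o(1))D$, against our assumption. So each remaining point has $\Psi^-_{i-1}$ near $1$ and $\Psi^-_i$ near $0$ for some $i\le k-\kappa$, and we put it in $V_{k+1-i}$.

Statement (i) is clear, and (ii) follows from Property A. Statement (iii) holds because $\Psi_i^+(y)\le\Psi_i^+(x)$ and $\Psi_i^-(y)\ge\Psi_i^-(x)$ whenever $y\in\mathrm{NE}(x)$.
\end{proof}

\section{Exact Result}\label{sec:exact}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix a large $k$ and use induction on $n$. Let $m=\lceil n/k\rceil-1$. If $m<k+k^{2/5}$, then Theorem~\ref{thm:SS} applies. So assume~\eqref{eq:range}, and let $m_k(\tau)\le M_k(n)$. By the induction hypothesis and~\eqref{eq:M}, each point lies in at most $D$ monotone $(k+1)$-sets. Reverse $\tau$ if needed and take the partition from Theorem~\ref{thm:stab}.

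It suffices to partition $\tau$ into $k$ decreasing sets. By convexity these sets contain at least $M_k(n)$ decreasing $(k+1)$-sets. So $m_k(\tau)=M_k(n)$, and there is no increasing $(k+1)$-set.

If $m\le k^{10}$, then $V_0$ is empty and each $V_i$ is decreasing, so we are done. Assume that $m>k^{10}$. Move to $V_0$ every point that lies in more than $k^{-5}m$ increasing pairs inside its own class. Afterwards $|V_0|\le k^{-90}m$.

By (ii), if $S\subseteq V_i$ has at least $m/2$ points and $l\in\{k,k+1\}$, then $S$ contains at least $(1-O(k^{-8}))|S|^l/l!$ decreasing $l$-sets. Put $n_i=|V_i|/m$. Since $m_k(\tau)\le k\binom{m+1}{k+1}$, we obtain $\sum_{i\ge1} n_i^{k+1}\le k+O(k^{-7})$. Also $\sum_{i\ge1} n_i\ge k-k^{-90}$. Therefore
\[
\sum_{i=1}^k\big(n_i^{k+1}-1-(k+1)(n_i-1)\big)=O(k^{-7}).
\]
Each summand is a non-negative convex function of $n_i$ that vanishes at $1$ and has order $k^{-6}$ at $1\pm k^{-4}$. Hence $|n_i-1|\le k^{-4}$ for all $i\ge1$.

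For any point $x$, let $\delta_im$ be the number of points of $V_i$ that form an increasing pair with $x$. Counting the decreasing $(k+1)$-sets made of $x$ and $k$ points of one class gives
\[
\sum_{i:\ \delta_i\le1/3}(1-\delta_i)^k\le1+O(k^{-3}).
\]
This has two consequences. First, for every $x$, at most one $i$ has $\delta_i<1/(2k)$. Second, if $x\in V_i$ with $i\ge1$, then the $i$th term is at least $1-k^{-4}$, so $\delta_jm\ge g:=2m\log k/k$ for all $j\ne i$. By (iii), these points of $V_j$ are NE of $x$ if $j<i$, and SW of $x$ if $j>i$.

Say that $x$ is \emph{below} $V_i$ if at least $m/(4k)$ points of $V_i$ are NE of $x$, and \emph{above} $V_i$ if at least $m/(4k)$ are SW of $x$. Every point is below or above all classes but at most one. Let $s$ be the largest index such that $x$ is below $V_s$, with $s=0$ if there is none. Assign $x$ to a new class $V_i'$, where $i=\min(s+1,k)$. Then $V_i\subseteq V_i'$ for all $i\ge1$, so $|V_i'|\le2m$.

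Let $x\in V_i'$. If $i>1$, then $x$ is below a class of index at least $i-1$. If $i<k$, then $x$ is below neither $V_i$ nor $V_{i+1}$, so it is above one of them. Building increasing sets through consecutive classes, we get
\[
v^+_{i-1}(x)\ge\frac{g^{i-1}}{8\log k},\qquad v^-_{k-i}(x)\ge\frac{g^{k-i}}{8\log k}.
\]
So an increasing pair inside $V_i'$ is a consecutive pair in at least $g^{k-1}/(64\log^2k)$ increasing $(k+1)$-sets, and each such set has only $k$ consecutive pairs. On the other hand, the pair lies in at most $\binom{2m}{k-1}\le(6m/k)^{k-1}$ of the $(k+1)$-subsets of $V_i'$. If there are $z$ such pairs in total, then
\[
m_k(\tau)\ge\sum_{i=1}^k\binom{|V_i'|}{k+1}+z\Big(\frac mk\Big)^{k-1}\left(\frac{(2\log k)^{k-1}}{64k\log^2k}-6^{k-1}\right).
\]
The sum is at least $M_k(n)$, and the coefficient of $z$ is positive. So $z=0$, and $V_1',\dots,V_k'$ is the required partition.
\end{proof}

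\section{Conclusion}

Theorem~\ref{thm:main} leaves Conjecture~\ref{con} open for only finitely many $k$. We have not computed $k_0$, and we prove nothing new for $3\le k<k_0$.

The bound $a_{ij}\ge w_{ij}$ for the mirror coupling has no error term and holds for every $k$, as long as $i+j\le k$. That coupling, however, gives too little weight to a point lying in the middle of both an increasing and a decreasing sequence of length about $m$. This is why the inner cells use independent sets, which in turn forces asymptotic estimates. Measures for which $a(x)+f(x)\ge1$ holds exactly at every point would settle the remaining cases.

\appendix
\section{Estimates for random subsets}

Given the first $s$ positions, with $N_s=i$, position $s+1$ belongs to $T$ with probability $(k-i)/(m-s)$. We estimate such probabilities by~\eqref{eq:haz}.

\begin{proof}[Proof of Lemma~\ref{lem:est}]
(a) At $v=\binom ri$, \eqref{eq:psiphi} gives $\psi_i\le\P(N_r^*\ge i)$ and $1-\psi_i\le\P(N_r^*\le i)$. The law of $N^*_r$ is unimodal, with mode $\lfloor(r+1)(k+2)/(m+3)\rfloor=pr+O(1)$. If $i$ is at least the mode, then
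\[
\P(N_r^*\ge i)\le3\sigma_i\P(N_r^*=i)+\P(N_r^*\ge i+2\sigma_i)\le3\sigma_i\theta_i(v)+\eps.
\]
If $i$ is at most the mode, the same bound holds for $\P(N_r^*\le i)$. The modes for $r$ and $r+1$ differ by at most one, so one of these cases applies at both ends of each linear piece. Interpolation finishes the proof.

(b) Let $j=\lfloor2k/3\rfloor$. Fix the first $h$ and the last $j$ elements, occupying the first $s$ and the last $\bar s$ positions. We may assume that $s$ and $\bar s$ are typical. With $b(M,l)=\binom Ml p^lq^{M-l}$, the joint probability divided by the product of the two probabilities is
\[
\frac{b(m-s-\bar s,\,k-h-j)}{b(m-\bar s,\,k-j)}\cdot\frac{b(m,k)}{b(m-s,\,k-h)}.
\]
In all four terms, $Mpq$ has order $kq$ and $|l-pM|=O(\sqrt{kq}\log k)$. So the de Moivre--Laplace formula
\[
b(M,l)=(1+o(1))(2\pi Mpq)^{-1/2}\exp\big(-(l-pM)^2/(2Mpq)\big)
\]
applies. Replacing $(M,l)$ by $(M-s,l-h)$ changes $M$ by a factor $1+O(h/k)$, and changes $l-pM$ by at most $\sigma_h$. The exponent thus changes by $O(\sqrt{h/k}\log^2k)=o(1)$. Both fractions are therefore $1+o(1)$.

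(c) We show that if $1-\psi_i(v)$ is substantial, then so is $1-\psi_i(2v+1)$. Let $\binom ri\le v<\binom{r+1}i$ and $l=\lfloor r/i\rfloor$. Then $\P(N_r<i)$ is substantial, and so $pr\le i+\sigma_i$. If $N_r<i$, then $T$ misses one of $i$ fixed disjoint blocks of length $l$. Hence $(1-k/m)^l$ is substantial.

Except with negligible probability, $|N_r-pr|\le\sigma_i$. In that case, by~\eqref{eq:haz}, each of the next $l+2$ positions is missed with conditional probability $q(1+o(p))\ge(1-k/m)^2$. Thus $\P(N_{r+l+2}<i)$ is substantial. Finally,
\[
\binom{r+l+2}i\ge\Big(1+\frac{l+1}{r+1}\Big)^i\binom{r+1}i\ge2\binom{r+1}i>2v+1.
\]

(d) Both $\P(N_r\ge i)$ and $\P(N_r\le i)\ge\P(N_{r-1}<i)$ are substantial. By unimodality $\P(N_r=i)$ is substantial, so $r$ is typical for $i$. Moreover,
\[
\frac{\P(N_r=i-1)}{\P(N_r=i)}=\frac{i}{r-i+1}\cdot\frac{m-r-k+i}{k-i+1}\ge\frac q{4k}.
\]
Given $N_r=i-1$, the next $L$ positions contain at least two elements of $T$ with probability $\Omega(1)$, by~\eqref{eq:haz}. This deals with the first event. Given $N_r=i$, we have $R_i<v$ with probability $v/\binom ri\ge1/(i+1)$. Independently of that, the next $L$ positions are all missed with probability $(1+o(1))q^L=\Omega(q^6)$. This deals with the second event.
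\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:three}]
The term $\phi_i(v+v')$ is concave in each variable, and all other terms are linear between breakpoints. So it suffices to take $v'=\binom r{i-1}$ and $v=\binom si$. Denote the left side by $g_s$, and put $\theta=\theta_{i-1}(v')=\P(N_r^*=i-1)$.

If $r$ is below the typical range for $i$, then $\phi_{i-1}(v')$ and $\theta$ are negligible, and the claim is clear. If $r$ is above that range, then $1-\phi_{i-1}(v')$ and $\theta$ are negligible, both for $r$ and for the largest typical value. The claim for $r$ then follows from the claim for that value, since $\phi_i(v+v')$ increases with $v'$. So assume that $r$ is typical.

Let $\omega_s$ be the slope of $\phi_i$ on $[\binom si,\binom{s+1}i]$, and let $\nu_s=\omega_s\binom s{i-1}$ be its increase there. By~\eqref{eq:atoms}, $\omega_{s+1}=(1-\pi_s)\omega_s$, where $\pi_s=(k+1-i)/(m-s)$. Call $s$ \emph{near} if $|ps-i|\le2\sigma_i$. The sum of $\nu_s$ over all other $s$ is negligible. For near $s$ we have
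\[
\pi_s=p+o(\eta pq),\qquad \frac{i-1}{s+1}=p+o(\eta pq),
\]
the first by~\eqref{eq:haz} and the second because $\sigma_i/i\le qk^{-1/10}\log k$. Consequently
\[
\frac{\nu_{s+1}}{\nu_s}=\frac{1-\pi_s}{1-(i-1)/(s+1)}=1+o(p).
\]
Also $\nu_r=\theta(k+2-i)/(m+1-r)=(p+o(\eta pq))\theta$. Hence $\nu_s=(1+o(1))p\theta$ for $|s-r|\le L$.

For $s\ge r$, the numbers $v$ and $v+v'$ lie in the same linear piece, so
\begin{equation}\label{eq:gs}
g_s=\omega_sv'+t(\nu_r+\dots+\nu_{s-1}-\theta),\qquad g_{s+1}-g_s\ge\nu_s(t-\pi_s).
\end{equation}
In particular $g_r=(p-t+o(\eta pq))\theta$.

For $s<r$, adding $v'$ moves the whole $s$th piece beyond $\binom{s+1}i$. Therefore
\begin{equation}\label{eq:gback}
g_s-g_{s+1}\ge\nu_s(\pi_s-t).
\end{equation}
If $s\le r-L$, then $v'\ge(1-p/2)^{-2/p}\binom{s+1}{i-1}\ge2\binom{s+1}{i-1}$, so the piece moves beyond $\binom{s+2}i$. In this case $\pi_s$ in~\eqref{eq:gback} can be replaced by $1-(1-\pi_s)(1-\pi_{s+1})$, which exceeds $p_+$ for near $s$. The indices that are not near cost at most $p\eps$ in total in~\eqref{eq:gback}.

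Let $t\in\{p_0,p_+\}$. For $s\le r$, the last paragraph gives
\[
g_s\ge g_r-O\big(Lp\theta(t-p)\big)-p\eps\ge-O(t-p)\theta-p\eps.
\]
For near $s\ge r$, \eqref{eq:gs} gives $g_s\ge g_r$. For larger $s$ we have $g_s\ge t(\phi_i(v)-1)\ge-p\eps$.

Let $t=p_-$. For $s<r$, \eqref{eq:gback} gives $g_s\ge g_r-p\eps$. For $s\ge r+L$, \eqref{eq:gs} gives $g_s\ge(2-o(1))t\theta$. For $s=r+l$ with $0\le l\le L$, we have $\omega_sv'=(1+o(1))pq^l\theta$, so
\[
g_s=(1+o(1))\,t\theta\,\big(40q^{l-1}+pl\big)-t\theta.
\]
It remains to check that $40q^{l-1}+pl\ge3/2$. This is clear if $l\le1$ or $pl\ge3/2$. Otherwise $p<3/4$, so $q^{l-1}\ge e^{-2pl}\ge e^{-3}$, and $40e^{-3}>3/2$.
\end{proof}

\end{document}
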